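\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tp}{\mathrm{T}}
\DeclareMathOperator{\Cov}{Cov}
\newenvironment{cproof}[1]{\noindent\textit{Proof of Claim \ref{#1}}.}{\hfill$\diamondsuit$\par\vspace{2.5mm}}

\title{A local sum-of-squares Tur\'an theorem and\\ a conjecture of de Klerk and Pasechnik}
\author{Claude}
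\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2002, de Klerk and Pasechnik derived from the Motzkin--Straus theorem a hierarchy $\vartheta^{(0)}(G)\geq\vartheta^{(1)}(G)\geq\cdots$ of semidefinite upper bounds on the stability number $\alpha$ of a graph $G$, and conjectured that $\vartheta^{(\alpha-1)}(G)=\alpha$. Gvozdenovi\'c and Laurent verified this for $\alpha\leq 8$. In this paper, we prove the conjecture for all graphs. It follows from a stronger local theorem: if $H$ has clique number $\omega$, and $c(uv)$ is the maximum order of a clique through the edge $uv$, then
\[
\Big(\sum_v y_v^2\Big)^{\omega-1}\bigg(\Big(\sum_v y_v^2\Big)^2-2\sum_{uv\in E(H)}\frac{c(uv)}{c(uv)-1}\,y_u^2y_v^2\bigg)
\]
is a sum of squares. Additionally, we extend to all levels a recursive bound on $\vartheta^{(r)}$ that Gvozdenovi\'c and Laurent proved for small $r$. Finally, we show that the level $\alpha-1$ is best possible for every $\alpha\geq 2$: there are graphs of arbitrarily large order $n$ with stability number $\alpha$ and $\vartheta^{(\alpha-2)}=\Omega(n^{1/\alpha^2})$.
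\end{abstract}

\section{Notation}

All graphs are finite and simple. We write $A(G)$, $\alpha(G)$, $\omega(G)$ and $\overline{G}$ for the adjacency matrix, stability number, clique number and complement of $G$. The identity and all-ones matrices are $I$ and $J$. We use the letter $G$ when discussing stable sets and $H$ when discussing cliques.

Let $\C_s$ be the family of cliques of order $s$ in $H$. For a clique $T$, let $N(T)$ be the set of vertices adjacent to every vertex of $T$. The subgraph induced by $N(T)$ is the \emph{link} of $T$. We abbreviate $T\cup\{v\}$ to $T+v$ and $T\setminus\{v\}$ to $T-v$.

Each vertex $v$ carries a variable $x_v$, and we put
\[
L:=\sum_v x_v,\qquad x^T:=\prod_{v\in T}x_v .
\]
For forms $f,g$ of the same degree, $f\succeq g$ means that $f-g$ is a nonnegative combination of monomials and of products of a monomial with the square of a linear form. This relation is preserved under addition and under multiplication by a form with nonnegative coefficients. If $f\succeq 0$, then $f(y_1^2,\ldots,y_n^2)$ is a sum of squares.

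\section{A brief introduction to sum-of-squares bounds on the stability number}

The Motzkin--Straus theorem \cite{MS} says that $\alpha(G)$ is the least $t$ for which the matrix $t(A(G)+I)-J$ is copositive, that is, defines a quadratic form which is nonnegative on the nonnegative orthant. Copositivity is hard to test, and Parrilo \cite{Parrilo} proposed to replace it by membership in the cones
\[
\mathcal{K}^{(r)}:=\Big\{M:\ \Big(\sum_i y_i^2\Big)^r\sum_{i,j}M_{ij}y_i^2y_j^2\ \text{is a sum of squares}\Big\}.
\]
De Klerk and Pasechnik \cite{dKP} introduced the resulting semidefinite bounds
\[
\vartheta^{(r)}(G):=\min\big\{t:\ t(A(G)+I)-J\in\mathcal{K}^{(r)}\big\}.
\]
These decrease with $r$, and $\vartheta^{(0)}$ is Schrijver's strengthening of the Lov\'asz number. Pe\~na, Vera and Zuluaga \cite{PVZ} studied the weaker bounds
\[
\nu^{(r)}(G):=\min\big\{t:\ L^r\cdot\bm{x}^{\tp}\big(t(A(G)+I)-J\big)\bm{x}\succeq 0\big\}.
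\]
Evaluating at the indicator vector of a maximum stable set shows that
\begin{equation}\label{eq:sandwich}
\alpha(G)\leq\vartheta^{(r)}(G)\leq\nu^{(r)}(G).
\end{equation}
It was proved in \cite{dKP} that $\vartheta^{(r)}(G)<\alpha(G)+1$ for $r\geq\alpha(G)^2$, and the following conjecture was posed there.

\begin{conjecture}[de Klerk--Pasechnik \cite{dKP}]\label{conj:dKP}
Every graph $G$ with $\alpha(G)=\alpha$ satisfies $\vartheta^{(\alpha-1)}(G)=\alpha$.
\end{conjecture}

De Klerk and Pasechnik settled the case $\alpha\leq2$. This was extended to $\alpha\leq 6$ by Pe\~na, Vera and Zuluaga \cite{PVZ} and to $\alpha\leq 8$ by Gvozdenovi\'c and Laurent \cite{GL}. For a long time it was not known whether the hierarchy always reaches $\alpha(G)$ at all. Laurent and Vargas proved that it does for graphs without critical edges \cite{LV1}, and reduced the general question to the effect of adding an isolated vertex \cite{LV2}. Schweighofer and Vargas \cite{SV} then proved finite convergence for all graphs, without a bound on the level. For a further hierarchy with finite convergence, see \cite{VVD}. To our knowledge, Conjecture \ref{conj:dKP} has remained open for every $\alpha\geq 9$.

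Another line of research replaces the clique number by local quantities. For a clique $S$ of a graph $H$, let $c(S)$ be the maximum order of a clique containing $S$, and put
\[
F_H(\bm{x}):=2\sum_{uv\in E(H)}\frac{c(uv)}{c(uv)-1}\,x_ux_v .
\]
The weighted Motzkin--Straus inequality states that
\begin{equation}\label{eq:wMS}
F_H(\bm{x})\leq L^2\qquad\text{for all }\bm{x}\geq 0 .
\end{equation}
It appears in Brada\v{c}'s proof \cite{Bradac} of a local Tur\'an theorem, which was also found by Malec and Tompkins \cite{MT}. Liu and Ning \cite{LN} combined \eqref{eq:wMS} with the Cauchy--Schwarz inequality to obtain their local spectral Tur\'an theorem. The numbers $c(S)$ for larger cliques were used by Kirsch and Nir \cite{KN} and by Arag\~ao and Souza \cite{AS}. We apply the local weights of \cite{Bradac,LN} to cliques of every order in turn.

We shall need the following standard fact.

\begin{lemma}\label{lem:even}
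Let $f$ be a form of degree $d$ such that $f(y_1^2,\ldots,y_n^2)$ is a sum of squares. Then $f$ is a sum of terms $x^Tp^2$, where $T$ is a set of indices and $p$ is a form with $|T|+2\deg p=d$.
\end{lemma}

\begin{proof}
Write $f(y_1^2,\ldots,y_n^2)=\sum_i q_i^2$ with forms $q_i$ of degree $d$. Group the monomials of $q_i$ according to the parities of their exponents, so that $q_i=\sum_T y^Tp_{i,T}(y_1^2,\ldots,y_n^2)$. Averaging over all sign changes of the $y_j$ removes the cross terms, and leaves $f=\sum_{i,T}x^Tp_{i,T}^2$.
\end{proof}

In particular, the case $d=2$ shows that $M\in\mathcal{K}^{(0)}$ if and only if $\bm{x}^{\tp}M\bm{x}\succeq0$.

\section{A local version of the de Klerk--Pasechnik conjecture}

In this section we show that \eqref{eq:wMS} itself has a certificate at the level predicted by Conjecture \ref{conj:dKP}.

\begin{theorem}\label{thm:local}
Let $H$ be a graph with clique number $\omega\geq 2$. Then
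\[
L^{\omega-1}\big(L^2-F_H(\bm{x})\big)\succeq 0 .
\]
\end{theorem}

The certificate comes from a recursion on cliques. We set it up for a more general function $c$, since this will be needed in Section \ref{sec:lower}. Let $m\geq2$ be an integer. A real function $c$ on the cliques of $H$ of orders $2,\ldots,m+1$ is \emph{$m$-admissible} if
\begin{enumerate}
\item[(A1)] $c(S)\geq|S|$ when $|S|\leq m$, and $c(S)>m$ when $|S|=m+1$;
\item[(A2)] $c(S)\geq c(R)$ whenever $S\subseteq R$.
\end{enumerate}
Given such a function, put $\sigma(T):=1$ for $T\in\C_1$. For $s=2,\ldots,m+1$ in turn and $S\in\C_s$, define
\begin{equation}\label{eq:kappa}
\tau(S):=\sum_{v\in S}\sigma(S-v),\qquad
\kappa(S):=\frac{c(S)}{s\,(c(S)-s+1)}\,\tau(S),
\end{equation}
and, if $s\leq m$,
\begin{equation}\label{eq:sigma}
\sigma(S):=\kappa(S)\sqrt{\frac{(s-1)(c(S)-s)}{c(S)}} .
\end{equation}
By (A1), these are well-defined nonnegative numbers. For $2\leq s\leq m+1$, consider the form of degree $s$
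\begin{equation}\label{eq:Y}
Y_s:=L\sum_{T\in\C_{s-1}}\sigma(T)^2x^T-\sum_{S\in\C_s}\kappa(S)\tau(S)\,x^S .
\end{equation}
An edge $uv$ has $\tau(uv)=2$ and $\kappa(uv)=c(uv)/(c(uv)-1)$. Hence
\begin{equation}\label{eq:Y2}
Y_2=L^2-2\sum_{uv\in E(H)}\frac{c(uv)}{c(uv)-1}\,x_ux_v .
\end{equation}

\begin{lemma}\label{lem:chain}
If $c$ is $m$-admissible, then $L^{m-1}Y_2\succeq Y_{m+1}$.
\end{lemma}

\begin{proof}
Fix $s$ with $2\leq s\leq m$. We shall prove that $LY_s\succeq Y_{s+1}$, beginning with two properties of the weights.

\begin{claim}\label{cl:identity}
For every $S\in\C_s$, we have $\kappa(S)\tau(S)=\sigma(S)^2+\kappa(S)^2$.
\end{claim}

\begin{cproof}{cl:identity}
Write $c=c(S)$. By \eqref{eq:kappa} and \eqref{eq:sigma}, the two sides equal $\kappa(S)^2/c$ multiplied by $s(c-s+1)$ and by $(s-1)(c-s)+c$, respectively. These two factors are equal.
\end{cproof}

\begin{claim}\label{cl:CS}
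For every $R\in\C_{s+1}$,
\[
\kappa(R)\tau(R)+2\sum_{u\in R}\kappa(R-u)^2\geq\Big(\sum_{u\in R}\kappa(R-u)\Big)^2 .
\]
\end{claim}

\begin{cproof}{cl:CS}
Write $c=c(R)$ and $K=\sum_{u\in R}\kappa(R-u)$. By (A1), we have $c>s$. By (A2), we have $c(R-u)\geq c$ for each $u\in R$. Since $(z-s)/z$ increases with $z$, it follows from \eqref{eq:sigma} that
\[
\tau(R)=\sum_{u\in R}\sigma(R-u)\geq K\sqrt{\frac{(s-1)(c-s)}{c}} .
\]
Therefore,
\[
\kappa(R)\tau(R)=\frac{c}{(s+1)(c-s)}\,\tau(R)^2\geq\frac{s-1}{s+1}\,K^2 .
\]
The Cauchy--Schwarz inequality gives $2\sum_{u\in R}\kappa(R-u)^2\geq 2K^2/(s+1)$. Adding the two estimates proves the claim.
\end{cproof}

For $T\in\C_{s-1}$, define the linear form $\ell_T:=\sum_{v\in N(T)}\kappa(T+v)\,x_v$.

\begin{claim}\label{cl:coeff}
All coefficients of the form
\[
Z_s:=LY_s-Y_{s+1}-\sum_{T\in\C_{s-1}}x^T\big(\sigma(T)L-\ell_T\big)^2
\]
are nonnegative.
\end{claim}

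\begin{cproof}{cl:coeff}
By the definition of $\tau$,
\[
\sum_{T\in\C_{s-1}}\sigma(T)\,x^T\ell_T=\sum_{S\in\C_s}\kappa(S)\tau(S)\,x^S .
\]
Thus $Y_s=\sum_T\sigma(T)x^T(\sigma(T)L-\ell_T)$, and so
\begin{align*}
LY_s-\sum_{T\in\C_{s-1}}x^T\big(\sigma(T)L-\ell_T\big)^2
&=\sum_{T\in\C_{s-1}}x^T\ell_T\big(\sigma(T)L-\ell_T\big)\\
&=L\sum_{S\in\C_s}\kappa(S)\tau(S)\,x^S-\sum_{T\in\C_{s-1}}x^T\ell_T^2 .
\end{align*}
Subtracting $Y_{s+1}$ and using Claim \ref{cl:identity}, we obtain
\begin{equation}\label{eq:Z}
Z_s=L\sum_{S\in\C_s}\kappa(S)^2x^S+\sum_{R\in\C_{s+1}}\kappa(R)\tau(R)\,x^R-\sum_{T\in\C_{s-1}}x^T\ell_T^2 .
\end{equation}
Only the last sum contributes negatively. Its monomials have the form $x^Tx_ux_v$ with $T\in\C_{s-1}$ and $u,v\in N(T)$. We compute the coefficient of such a monomial in \eqref{eq:Z}.

\smallskip
\emph{Case 1: $u=v$.} The monomial determines $u$ as its repeated variable, and hence determines $T$. The first and the last sums each contain it with coefficient $\kappa(T+u)^2$. Its coefficient in $Z_s$ is $0$.

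\smallskip
\emph{Case 2: $u\neq v$ and $uv\notin E(H)$.} Now $uv$ is the only non-edge in $T+u+v$, so $T$ is again determined. The cliques of order $s$ in this set are $T+u$ and $T+v$. The coefficient is
\[
\kappa(T+u)^2+\kappa(T+v)^2-2\kappa(T+u)\kappa(T+v)\geq0 .
\]

\emph{Case 3: $uv\in E(H)$.} The monomial is $x^R$ for a clique $R\in\C_{s+1}$. In the last sum it arises once for each ordered pair $(a,b)$ of distinct vertices of $R$. The coefficient is
\[
\sum_{a\in R}\kappa(R-a)^2+\kappa(R)\tau(R)-\sum_{a\neq b}\kappa(R-a)\kappa(R-b),
\]
which is nonnegative by Claim \ref{cl:CS}.
\end{cproof}

Claim \ref{cl:coeff} gives $LY_s\succeq Y_{s+1}$ for $2\leq s\leq m$. Consequently,
\[
L^{m-1}Y_2-Y_{m+1}=\sum_{s=2}^{m}L^{m-s}\big(LY_s-Y_{s+1}\big)\succeq0,
\]
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Take $m=\omega$, and let $c(S)$ be the maximum order of a clique containing $S$. This function is $\omega$-admissible, and $Y_2=L^2-F_H(\bm{x})$ by \eqref{eq:Y2}. Every $T\in\C_\omega$ has $c(T)=\omega$, so $\sigma(T)=0$ by \eqref{eq:sigma}. Since $\C_{\omega+1}$ is empty, we have $Y_{\omega+1}=0$. The theorem now follows from Lemma \ref{lem:chain}.
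\end{proof}

Conjecture \ref{conj:dKP} follows, even for the weaker hierarchy $\nu^{(r)}$.

\begin{theorem}\label{thm:dKP}
Every graph $G$ with $\alpha(G)=\alpha$ satisfies $\vartheta^{(\alpha-1)}(G)=\nu^{(\alpha-1)}(G)=\alpha$.
\end{theorem}

\begin{proof}
If $\alpha=1$, then $\alpha(A(G)+I)-J$ is the zero matrix. Let $\alpha\geq2$ and $H=\overline{G}$, so that $\omega(H)=\alpha$ and $A(G)+I=J-A(H)$. Every edge $e$ of $H$ satisfies $c(e)/(c(e)-1)\geq\alpha/(\alpha-1)$. Hence
\[
\bm{x}^{\tp}\big(\alpha(A(G)+I)-J\big)\bm{x}=(\alpha-1)L^2-\alpha\,\bm{x}^{\tp}A(H)\bm{x}\succeq(\alpha-1)\big(L^2-F_H(\bm{x})\big).
\]
Multiplying by $L^{\alpha-1}$ and applying Theorem \ref{thm:local}, we get $\nu^{(\alpha-1)}(G)\leq\alpha$. The assertion follows from \eqref{eq:sandwich}.
\end{proof}

\begin{remark}
When $c$ is constant, the relation $LY_s\succeq Y_{s+1}$ is a linearized form of the Moon--Moser inequality \cite{MM} between the numbers of cliques of orders $s-1$, $s$ and $s+1$, and Cases 1--3 are the double count behind that inequality. The linearization avoids products of clique counts, and this keeps the degree at $s+1$. In the local setting, Case 2 is analogous to the step in \cite{Bradac,LN} that moves weight between two nonadjacent vertices.
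\end{remark}

\begin{example}
Let $\omega(H)=2$. Then $\kappa(e)=2$ and $\sigma(e)=0$ for every edge $e$, and the certificate reads
\[
L\big(L^2-2\bm{x}^{\tp}A(H)\bm{x}\big)=\sum_v x_v\Big(L-2\sum_{u\in N(v)}x_u\Big)^2+4\sum_{uv\in E(H)}\ \sum_{w\notin N(u)\cup N(v)}x_ux_vx_w .
\]
For $H=C_5$, this is Parrilo's certificate \cite{Parrilo} for the Horn matrix.

For larger cliques, the local inequality has equality cases that the uniform one lacks. Let $H$ be $K_\omega$ with a pendant edge $uv$, where $\omega\geq3$, and let $\bm{x}$ be the indicator vector of $\{u,v\}$. Then $L^2-F_H(\bm{x})=0$, whereas $L^2-\frac{\omega}{\omega-1}\bm{x}^{\tp}A(H)\bm{x}>0$.
\end{example}

\section{A recursive bound for the lower levels}\label{sec:lower}

For a stable set $S$ of $G$, let $G\setminus S^\perp$ be the graph obtained by deleting $S$ and all its neighbors. We set $\vartheta^{(0)}=0$ for the graph with no vertices. Gvozdenovi\'c and Laurent \cite{GL} deduced their cases of Conjecture \ref{conj:dKP} from the inequality
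\[
\vartheta^{(r)}(G)\leq r+\max_{S\text{ stable},\ |S|=r}\vartheta^{(0)}(G\setminus S^\perp).
\]
They proved it for $r\leq\min\{\alpha(G)-1,6\}$, and for $r=7$ when $\alpha(G)=8$. Lemma \ref{lem:chain} yields it at every level.

\begin{theorem}\label{thm:GL}
Let $G$ be a graph and $1\leq r\leq\alpha(G)-1$. Then
\[
\vartheta^{(r)}(G)\leq\nu^{(r)}(G)\leq r+\max_{S\text{ stable},\ |S|=r}\vartheta^{(0)}(G\setminus S^\perp).
\]
\end{theorem}

\begin{proof}
Denote the maximum by $\theta$, and put $t=r+\theta$. Taking $S$ inside a maximum stable set shows that $\theta\geq\alpha(G)-r\geq1$. If $\theta=1$, then $r=\alpha(G)-1$ and Theorem \ref{thm:dKP} applies. So assume $\theta>1$. Let $H=\overline{G}$ and $k_j=\sum_{S\in\C_j}x^S$.

\begin{claim}\label{cl:top}
$(\theta-1)Lk_{r+1}\succeq(r+2)\,t\,k_{r+2}$.
\end{claim}

\begin{cproof}{cl:top}
For $S\in\C_r$, put $h_S=\sum_{v\in N(S)}x_v$, and let $e_S$ be the sum of $x_ux_v$ over the edges $uv$ of the link of $S$. This link is the complement of $G\setminus S^\perp$. Since $\vartheta^{(0)}(G\setminus S^\perp)\leq\theta$, Lemma \ref{lem:even} gives
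\[
\theta(h_S^2-2e_S)-h_S^2\succeq0 .
\]
Multiplying by $x^S$ and summing over $S$, we find
\begin{equation}\label{eq:top1}
(\theta-1)\sum_{S\in\C_r}x^Sh_S^2\succeq\theta(r+2)(r+1)\,k_{r+2}.
\end{equation}
Sort the monomials of $\sum_Sx^Sh_S^2$ into the three cases of Claim \ref{cl:coeff}. Their coefficients are $1$, $2$ and $(r+2)(r+1)$, respectively. The same monomials have coefficients $1$, $2$ and $r+2$ in $Lk_{r+1}$. Hence
\begin{equation}\label{eq:top2}
Lk_{r+1}+r(r+2)\,k_{r+2}\succeq\sum_{S\in\C_r}x^Sh_S^2 .
\end{equation}
The claim follows from \eqref{eq:top1} and \eqref{eq:top2}, because $\theta(r+1)-(\theta-1)r=t$.
\end{cproof}

Since $t>r+1$, the constant function $c=t$ is $(r+1)$-admissible. For this function, $\sigma$ takes a single value $\sigma_0$ on $\C_{r+1}$. By \eqref{eq:kappa}, \eqref{eq:Y} and Claim \ref{cl:top},
\[
Y_{r+2}=\sigma_0^2\Big(Lk_{r+1}-\frac{(r+2)\,t}{\theta-1}\,k_{r+2}\Big)\succeq0 .
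\]
Lemma \ref{lem:chain} now gives $L^rY_2\succeq0$. By \eqref{eq:Y2}, we have $(t-1)Y_2=\bm{x}^{\tp}(t(A(G)+I)-J)\bm{x}$. Therefore $\nu^{(r)}(G)\leq t$.
\end{proof}

\section{Sharpness of the level $\alpha-1$}

Graphs that need $\alpha-1$ levels of related hierarchies, such as $\nu^{(r)}$, were given in \cite{PVZ,VVD}. We prove that the full hierarchy $\vartheta^{(r)}$ also needs $\alpha-1$ levels, and that one level earlier it is not bounded by any function of $\alpha$.

\begin{theorem}\label{thm:sharp}
For every integer $\alpha\geq2$ there are a constant $\gamma>0$ and graphs $G$ of arbitrarily large order $n$ such that
\[
\alpha(G)=\alpha\qquad\text{and}\qquad\vartheta^{(\alpha-2)}(G)\geq\gamma\,n^{1/\alpha^2}.
\]
\end{theorem}

We use the clique-free pseudorandom graphs of Bishnoi, Ihringer and Pepe \cite{BIP}, with every vertex doubled. Let $q\geq5$ be a prime and let $\xi$ be a non-square in $\F_q$. For $d\geq2$, equip $\F_q^d$ with the bilinear form
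\[
\langle u,v\rangle=\xi u_1v_1+u_2v_2+\cdots+u_dv_d .
\]
Let $H_d$ be the graph on $\{v:\langle v,v\rangle=1\}$ in which $u$ and $v$ are adjacent when $\langle u,v\rangle=0$, and let $n_d$ be its order.

We need two classical facts (see \cite[Section~6.2]{LiN}). First, a nondegenerate symmetric bilinear form over $\F_q$ is determined up to isometry by its dimension and its determinant modulo squares. Second, $|n_d-q^{d-1}|\leq q^{(d-1)/2}$, and therefore
\begin{equation}\label{eq:nd}
\tfrac12q^{d-1}\leq n_d\leq2q^{d-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $H=H_{\alpha+1}$ and $G=\overline{H}$, and put $\varepsilon=4/\sqrt{q}$.

\begin{claim}\label{cl:links}
We have $\omega(H)=\alpha$. The link of every clique of order $j\leq\alpha-1$ is isomorphic to $H_{\alpha+1-j}$.
\end{claim}

\begin{cproof}{cl:links}
Cliques are orthonormal sets. The last $\alpha$ standard basis vectors form one. A clique of order $\alpha+1$ would be a basis with Gram determinant $1$, which is impossible since $\xi$ is a non-square. The orthogonal complement of a clique of order $j$ is nondegenerate, with dimension $\alpha+1-j$ and determinant $\xi$ modulo squares. This proves the second assertion.
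\end{cproof}

A \emph{random clique} will mean a uniformly random ordered clique of a specified order. By Claim \ref{cl:links}, cliques of the same order $j\leq\alpha-1$ have the same positive number of common neighbors. Hence every subsequence of a random clique is a random clique. Moreover, conditioned on some entries, the remaining entries form a random clique in the link of the given ones. For a real random variable $f$, write $\|f\|=(\E f^2)^{1/2}$.

The next claim is a version of the known expansion of swap walks in high-dimensional expanders \cite{AJT,DD}. We include a short proof.

\begin{claim}\label{cl:mixing}
Let $T$ be a clique of $H$, and suppose that $|T|+a+b\leq\alpha$. Let $(X,Y)$ be a random clique of order $a+b$ in the link of $T$, where $X$ consists of the first $a$ vertices. Then, for all real functions $f$ and $g$,
\[
|\Cov(f(X),g(Y))|\leq ab\,\varepsilon\,\|f(X)\|\,\|g(Y)\| .
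\]
\end{claim}

\begin{cproof}{cl:mixing}
We use induction on $a+b$, for all $T$ simultaneously. The case $ab=0$ is trivial.

Let $a=b=1$. The link is $H_d$ for some $d\geq3$, and it is regular of degree $n_{d-1}$. We may assume that $f$ has mean zero. Let $M$ be the orthogonality matrix of the points of the projective space of $\F_q^d$. Counting the points on one or two hyperplanes gives
\[
M^2=q^{d-2}I+\frac{q^{d-2}-1}{q-1}\,J .
\]
Each projective point contains either no vertex of $H_d$ or exactly two, namely $v$ and $-v$. Let $\bar f$ take the value $0$ on a point of the first kind and $f(v)+f(-v)$ on a point of the second kind, and define $\bar g$ similarly. Writing $|\cdot|$ for the Euclidean norm of a vector, we have $|\bar f|^2\leq2|f|^2$ and $|\bar g|^2\leq2|g|^2$. The entries of $\bar f$ sum to zero, so
\[
|f^{\tp}A(H_d)g|=|\bar f^{\,\tp}M\bar g|\leq|M\bar f|\,|\bar g|\leq2q^{(d-2)/2}|f|\,|g| .
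\]
Dividing by $n_dn_{d-1}$ and using \eqref{eq:nd}, we see that the covariance has absolute value at most $4q^{-(d-2)/2}\|f\|\|g\|\leq\varepsilon\|f\|\|g\|$.

In the remaining case we may assume by symmetry that $a\geq2$. Let $v$ be the first vertex of $X$. Then
\[
\Cov(f,g)=\Cov\big(\E[f\mid v],\,g\big)+\E\big[\Cov(f,g\mid v)\big].
\]
By induction applied to $(v,Y)$, the first term has absolute value at most $b\varepsilon\|f\|\|g\|$. By induction in the link of $T+v$, followed by the Cauchy--Schwarz inequality over $v$, the second has absolute value at most $(a-1)b\varepsilon\|f\|\|g\|$. The claim follows.
\end{cproof}

Define $\rho>0$ by
\begin{equation}\label{eq:rho}
e^5\,\alpha!\,\rho^{\alpha/2}\,\varepsilon=1,
\end{equation}
and take $q$ so large that $\rho\geq1$. Let $M_j$ be the number of ordered cliques of order $j$ in $H$, with $M_0=1$. We define a linear functional $\Lambda$ on the polynomials of degree at most $\alpha$. On a monomial whose set of variables is indexed by $S$, its value is
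\[
\begin{cases}\rho^{|S|}/M_{|S|}, & \text{if $S$ is a clique of $H$ (possibly empty)},\\ 0, & \text{otherwise}.\end{cases}
\]
Functionals that spread their weight over small cliques in this way are familiar from the planted clique problem; see \cite{MPW}.

\begin{claim}\label{cl:positive}
If $T\subseteq V(H)$ and $p$ is a polynomial of degree at most $s$, where $|T|+2s\leq\alpha$, then $\Lambda(x^Tp^2)\geq0$.
\end{claim}

\begin{cproof}{cl:positive}
We may assume that $T$ is a clique, since otherwise the value is $0$. The value is unchanged if, in $p$, we set $x_v=1$ for $v\in T$, replace higher powers of variables by first powers, and discard each monomial that does not correspond to a clique in the link of $T$. So let
\[
p=\sum_Cf(C)\,x^C,
\]
where $C$ runs over the cliques of order at most $s$ in that link. All random cliques below are taken in the link of $T$. We write $\|f\|_j$ for $\|f(C)\|$, where $C$ is a random clique of order $j$.

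The link contains $M_{|T|+i}/M_{|T|}$ ordered cliques of order $i$. Expand $p^2$, and group the pairs $(C_1,C_2)$ according to $j=|C_1\cap C_2|$, $a=|C_1\setminus C_2|$ and $b=|C_2\setminus C_1|$. This gives
\begin{equation}\label{eq:expand}
\frac{\Lambda(x^Tp^2)}{\Lambda(x^T)}=\sum_{j=0}^{s}\ \sum_{a,b=0}^{s-j}\frac{\rho^{j+a+b}}{j!\,a!\,b!}\ \E\big[f(C\cup X)f(C\cup Y)\big],
\end{equation}
where $(C,X,Y)$ is a random clique split into blocks of orders $j$, $a$ and $b$. Note that $|T|+j+a+b\leq\alpha$.

Define a linear operator $D$ on the functions on cliques of order at most $s$ in the link. If $|C|<s$, let $(Df)(C)$ be the average of $f(C+v)$ over $v\in N(T\cup C)$. If $|C|=s$, let $(Df)(C)=0$. Then $D$ is nilpotent, and $\|Df\|_j\leq\|f\|_{j+1}$ for $j<s$. Moreover, $\E[f(C\cup X)\mid C]=(D^af)(C)$. Put
\[
g:=\exp(\rho D)f,\qquad\Phi:=\sum_{j=0}^s\frac{\rho^j}{j!}\,\|g\|_j^2 .
\]
Replacing each expectation in \eqref{eq:expand} by $\E[(D^af)(C)\,(D^bf)(C)]$ turns the right-hand side into $\Phi$. To bound the error, apply Claim \ref{cl:mixing} in the link of $T\cup C$, and then the Cauchy--Schwarz inequality over $C$. We obtain
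\begin{equation}\label{eq:error}
\frac{\Lambda(x^Tp^2)}{\Lambda(x^T)}\geq\Phi-\varepsilon\sum_{j=0}^{s}\ \sum_{a,b=0}^{s-j}\frac{ab\,\rho^{j+a+b}}{j!\,a!\,b!}\,\|f\|_{j+a}\|f\|_{j+b}.
\end{equation}

It remains to bound $f$ in terms of $\Phi$. Since $\rho\geq1$, we have $\rho^j\|g\|_j\leq\sqrt{s!\,\rho^s\Phi}$ for all $j\leq s$. As $f=\exp(-\rho D)g$, it follows that
\[
\rho^i\|f\|_i\leq\sum_{j=i}^s\frac{\rho^j\|g\|_j}{(j-i)!}\leq e\sqrt{s!\,\rho^s\Phi}\qquad(0\leq i\leq s).
\]
Hence the term subtracted in \eqref{eq:error} is at most
\[
\varepsilon\,e^2s!\,\rho^s\,\Phi\sum_{j,a,b\geq0}\frac{ab\,\rho^{-j}}{j!\,a!\,b!}\leq\varepsilon\,e^5s!\,\rho^s\,\Phi\leq\Phi,
\]
where the last step uses $s\leq\alpha/2$ and \eqref{eq:rho}.
\end{cproof}

Now suppose that $t(A(G)+I)-J\in\mathcal{K}^{(\alpha-2)}$. By Lemma \ref{lem:even} and Claim \ref{cl:positive},
\[
t\,\Lambda\big(L^{\alpha-2}\,\bm{x}^{\tp}(A(G)+I)\bm{x}\big)\geq\Lambda(L^\alpha).
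\]
The functional $\Lambda$ vanishes on every monomial containing an edge of $G$, and it does not distinguish $x_v^2$ from $x_v$. So the left-hand side equals $t\,\Lambda(L^{\alpha-1})$.

Let $S(d,j)$ denote the Stirling numbers of the second kind. There are $S(d,j)M_j$ sequences of $d$ vertices whose set of entries is a clique of order $j$. Hence $\Lambda(L^d)=\sum_jS(d,j)\rho^j$ for $d\leq\alpha$. Since $S(\alpha,j)\geq S(\alpha-1,j-1)$, we get
\[
\Lambda(L^\alpha)\geq\rho\,\Lambda(L^{\alpha-1})>0,
\]
and therefore $t\geq\rho$.

Thus $\vartheta^{(\alpha-2)}(G)\geq\rho$, while $\alpha(G)=\alpha$ by Claim \ref{cl:links}. By \eqref{eq:rho}, we have $\rho=(4e^5\alpha!)^{-2/\alpha}q^{1/\alpha}$. By \eqref{eq:nd}, the order $n$ of $G$ lies between $q^\alpha/2$ and $2q^\alpha$. Letting $q$ tend to infinity through the primes finishes the proof.
\end{proof}

\section{Concluding remarks}

We have determined the exact number of levels that the hierarchy of de Klerk and Pasechnik needs in the worst case. Among graphs with stability number $\alpha\geq2$, the bound $\vartheta^{(\alpha-1)}$ is always exact, while $\vartheta^{(\alpha-2)}$ is unbounded. The certificate for exactness is explicit: it uses one square of a linear form for each nonempty stable set of order less than $\alpha$. It also certifies the local inequality \eqref{eq:wMS} at no extra cost in degree.

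We have not optimized the exponent in Theorem \ref{thm:sharp}. For $\alpha=2$ it is $1/4$, whereas the complements of Alon's triangle-free graphs \cite{Alon} attain the exponent $1/3$. We close with the corresponding question for larger $\alpha$.

\begin{problem}
For fixed $\alpha\geq3$, determine the order of growth of the maximum of $\vartheta^{(\alpha-2)}(G)$ over all graphs $G$ of order $n$ with stability number $\alpha$.
\end{problem}

\end{document}
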